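\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prb}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Switchings, absorption and Buratti's rearrangement problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Buratti conjectured in 2007 that, for every prime $p$, any $p-1$ nonzero elements of $\Z_p$, with repetitions allowed, can be signed and ordered so that their partial sums are distinct and nonzero. This is the multiset counterpart of Graham's rearrangement conjecture. It was open even for multisets with three distinct elements.

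We prove Buratti's conjecture for all sufficiently large primes. The main new ingredient is an absorber built from short additive relations, which needs no expansion of the underlying Cayley graph. We also apply it in a much smaller prime field and lift the result, in order to treat elements of high multiplicity.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime, and let $K_p$ be the complete graph on $\Z_p$. For $x\in\Z_p$, write $|x|$ for the least absolute value of a representative. The \emph{length} of the edge $\{x,y\}$ is $|x-y|$, and a \emph{list} is a multiset of lengths. A list of size $p-1$ is \emph{realizable} if it is the list of edge lengths of a Hamilton path. Equivalently, its entries can be given signs and an order $x_1,\ldots,x_{p-1}$ such that $0,\ x_1,\ x_1+x_2,\ldots,\ x_1+\cdots+x_{p-1}$ are pairwise distinct.

For sets, problems of this kind go back to Graham, who asked in 1971 whether every subset of $\Z_p\setminus\{0\}$ can be ordered with distinct partial sums. For large $p$ this follows from the works of Kravitz~\cite{Kr}, Bedert and Kravitz~\cite{BK}, M\"uyesser and Pokrovskiy~\cite{MP}, Bedert, Buci\'c, Kravitz, Montgomery and M\"uyesser~\cite{BBKMM}, and Pham and Sauermann~\cite{PS}. Nguyen, Tran and Vu~\cite{NTV} and Kuang and Wang~\cite{KW} then treated large subsets of all finite abelian groups, and the latter authors have since turned to general finite groups~\cite{KW2}.

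Once repetitions are allowed, signs become necessary, as the multiset $\{1,1,-1,-1\}$ shows. Buratti predicted that nothing more is needed, even when the partial sums have to fill the group; see~\cite{HR}.

\begin{conjecture}[Buratti]\label{conj}
For every odd prime $p$, every list of $p-1$ lengths is realizable.
\end{conjecture}

Horak and Rosa~\cite{HR} extended the conjecture to composite orders. They proved it when every length occurs twice and, as did Dinitz and Janiszewski~\cite{DJ}, when there are only two distinct lengths. Later work has relied mainly on explicit constructions. It covers the lengths $\{1,2,3\}$~\cite{CD}, further sets of small lengths~\cite{PP,OPPS,CO}, and families in which the length $1$ occurs often compared with the sizes of the other lengths~\cite{HR,AO}. The conjecture has been checked by computer for orders up to $37$~\cite{McP}. The case of three distinct lengths has remained open; see~\cite{AO} for a recent account. The analogous statement for matchings is a theorem of Preissmann and Mischler~\cite{PM}.

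We settle Conjecture~\ref{conj} for all but finitely many primes.

\begin{theorem}\label{thm:main}
There is an absolute constant $p_0$ such that, for every prime $p\ge p_0$, every list of $p-1$ lengths is realizable.
\end{theorem}

No assumption is made on the multiplicities. We do not estimate $p_0$, which is enormous, and we do not treat composite orders.

The path we seek is spanning, so there is no room for the local repairs of~\cite{PS,NTV}. It also lies in a Cayley graph that may have bounded degree and linear diameter, whereas the absorbers of~\cite{BBKMM,NTV} need a dense graph. We follow those two papers only when there are many distinct lengths. In the other cases we start from the cycle formed by one length and alter it locally. An overview is given in Section~\ref{sub:overview}.

\medskip
\noindent\textbf{Notation and organization.}
We write $m_c$ for the multiplicity of the length $c$, and $k$ for the number of distinct lengths. A \emph{$c$-edge} is an edge $\{x,x+c\}$. A \emph{dilation}, that is, multiplication by a nonzero element, preserves realizability. The \emph{distribution} of a list is the law of a random entry with a random sign.

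Throughout, $\Lambda$ is the logarithm of the order of the group, which is assumed large. We write $A\lll B$ if $A,B$ are fixed powers of $\Lambda$ and the exponent of $B$ is large enough in terms of that of $A$. Harmless rounding is ignored. Our concentration estimates use the inequalities of Chernoff, McDiarmid and Freedman, with failure probability at most $e^{-10\Lambda}$, and we take union bounds without comment.

Section~\ref{sec:switch} introduces the local operations, and Section~\ref{sec:random} proves two packing lemmas. Section~\ref{sec:spread} treats lists with no frequent length. Sections~\ref{sec:layout} and~\ref{sec:heavy} treat lists with a frequent length, and Section~\ref{sec:dense} treats lists with many distinct lengths. Section~\ref{sec:proof} completes the proof.

\section{Switches and patches}\label{sec:switch}

\subsection{Overview of the proof of Theorem~\ref{thm:main}}\label{sub:overview}
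The $g$-edges form a Hamilton cycle for every $g\ne0$. Our basic operation replaces most of this cycle, inside a union of long parallel segments, by edges of other lengths. We distinguish three regimes.

\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item (No frequent length.) Random choices produce a Hamilton path with roughly the right lengths but too many $g$-edges. We choose $g$ to be a sum of $O(\log p)$ entries in many ways. These relations give removable paths from $u$ to $u+g$, each of which can replace a nearby $g$-edge.
\item (A frequent length.) Here the Cayley graph may be too sparse for random arguments. After a dilation, each frequent length is either very small or belongs to an equidistributed family. We round this family to a prime field of polylogarithmic order, apply (1) there, and lift the result. Small lengths are placed by periodic patterns.
\item (Many distinct lengths.) Any two vertices are joined by many short paths, and a global absorber is available.
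\end{enumerate}

\subsection{Local operations}
Two edges $\{x,x+a\}$ and $\{x+d,x+d+a\}$ form a \emph{switch with shift $d$}. To \emph{perform} it is to replace them by $\{x,x+d\}$ and $\{x+a,x+a+d\}$. This changes the number of edges of each length by an even number. Given edge-disjoint switches in a multigraph, call two vertices \emph{linked} if they are connected once the two edges of each switch are regarded as touching. The next lemma is the familiar argument of Kotzig~\cite{Ko} for Euler tours.

\begin{lemma}\label{lem:merge}
Let a spanning multigraph consist of one path and $t$ cycles. If all vertices are linked, then performing $t$ of the switches gives a Hamilton path.
\end{lemma}

\begin{proof}
While there are several components, some switch has its edges in two of them. One of the two is a cycle, so performing the switch merges them.
\end{proof}

A \emph{patch} deletes and adds edges without changing degrees, and names edge-disjoint switches under which the ends of each deleted edge are linked. By Lemma~\ref{lem:merge}, vertex-disjoint patches applied to a Hamilton path give a Hamilton path after some of their switches are performed.

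Let $Q=(q_0,\ldots,q_h)$ be a path, with \emph{steps} $q_{i+1}-q_i$. If the \emph{rows} $q_i+J$ are disjoint, then $Q+J$ is a \emph{rectangle}. Its \emph{columns} are the translates of $Q$, and its \emph{height} is $h+1$. Suppose that $h$ is even, $\omega\ge3$ is odd, and $J=g\cdot[-1,\omega+1]$. A \emph{filling} is a path from $q_0$ to $q_0+\omega g$ whose set of inner vertices is $Q+g\cdot[1,\omega-1]$. The \emph{snake} is the filling that runs down and up the columns, using $g$-edges only in the first and last rows.

\begin{lemma}\label{lem:frame}
If all $g$-edges along the rows are present, then a patch inside the rectangle inserts any given filling. The other new edges, including those created by its switches, lie in the four outer columns and use each length an even number of times.
\end{lemma}

\begin{proof}
Delete the $g$-edges of $q_i+g\cdot[0,\omega]$ for all $i$. Add the filling, and add the edges $\{q_{2i-1},q_{2i}\}$ and their translates by $\omega g$. Name the switches formed by $\{q_{2i}-g,q_{2i}\}$ and $\{q_{2i+1}-g,q_{2i+1}\}$, and likewise on the right. All of $Q$ is then linked, as is all of $Q+\omega g$, and the filling joins the two.
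\end{proof}

The next lemma inserts arbitrary lengths. Its parity rule is the smallest case of the formula of Cohn and Lempel~\cite{CL}. Put $s=(p-1)/2$, and call $m_c$ minus the number of $c$-edges of a path the \emph{deficit} of $c$.

\begin{lemma}\label{lem:finish}
Let $P$ be a Hamilton path in which the deficits of all lengths $c\ne1$ are even and nonnegative. Suppose that their sum $N$ is divisible by $4$ and that the deficit of $s$ is at most $N/2$. Let $R$ be a set of vertices $x$ with $\{x,x+1\},\{x+1,x+2\}\in P$. If $|R\cap(R-b)\cap(R+c)|>6N$ for all $b,c$, then switches on these edges turn $P$ into a realization of the list.
\end{lemma}

\begin{proof}
Split the missing entries into groups $\{b,b,c,c\}$ with $(b,c)\ne(s,s)$. For one group, take $x$ such that the two-edge segments starting at $x$, $x+b$ and $x-c$ are still present. They are edge-disjoint, since $b,c\ge2$ and $b+c\not\equiv0,\pm1$. We may switch the first edge at $x$ with shift $b$ and the second with shift $-c$, or the first with shift $-c$ and the second with shift $b$.

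Close $P$ into an oriented cycle, and view each switch as a chord. A switch whose two edges are traversed in the same direction of $\Z_p$ reverses one of its arcs, and any other switch splits the cycle in two. Hence two switches of the first kind give a single cycle exactly when their chords do not cross, and any other two do so exactly when the chords cross. Our two options have switches of the same kinds, and the chords cross in exactly one of them. So one option works. It spoils at most $24$ choices of $x$ for each later group.
\end{proof}

\section{Random rectangles}\label{sec:random}

In this section we work in $\Z_q$, with $\Lambda=\log q$.

\begin{lemma}\label{lem:place}
Let $\Lambda\lll1/\rho\lll1/\kappa$, and let the probability measure $\mu$ give mass at most $\kappa$ to each interval of length $3W$. Let $T_1,T_2,\ldots$ each be a union of $O(\Lambda)$ intervals of length at most $W$, with $O(\rho q/W)$ intervals in all. Let $Y$ be an interval such that each translate of $Y+[-W,W]$ has mass at most $\rho$. Choose $t_1,t_2,\ldots$ in turn, uniformly subject to $T_i+t_i$ avoiding $Y$ and the earlier sets.

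Suppose that each $T_i'$ lies in $O(\Lambda)$ intervals of length $3W$, and that $\sum|T_i'|\le q$. Then with high probability, for every $x$,
\[
\sum_i\mu(T_i'+t_i-x)=\bigl(1+O(\Lambda\rho)\bigr)\frac1q\sum_i|T_i'|+O(\kappa^{1/3}).
\]
\end{lemma}

\begin{proof}
Let $Z^+$ be obtained by extending $Y$ and all earlier intervals by $W$ to the left. A position of $T_i$ is blocked only if one of its $O(\Lambda)$ left endpoints falls in $Z^+$. Since $|Z^+|=O(\rho q)$, the proportion of blocked positions is $O(\Lambda\rho)$. Thus the $i$th term has conditional mean at most $(1+O(\Lambda\rho))|T_i'|/q$. Each term is $O(\Lambda\kappa)$, so the upper bound follows.

The upper bound, applied to the extended intervals, shows that every translate of $Z^+$ has mass $O(\rho)$. While this holds, for each $z\in T_i'$, the elements $c$ for which the position $x+c-z$ is blocked have mass $O(\Lambda\rho)$. So the conditional mean is at least $(1-O(\Lambda\rho))|T_i'|/q$, which gives the lower bound.
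\end{proof}

The second lemma covers most of a regular set by rectangles. We obtain concentration by choosing random colour classes independently, a device of Alon and Yuster~\cite{AY}.

Fix $h$ with $\Lambda\lll h$, an integer $w\ge h^2$, and $\tau=\lfloor w/h^2\rfloor$. Call a probability measure \emph{spread} if each interval of length $10wh$ has mass at most $h^{-20}$. For $U\subseteq\Z_q$, put
\[
r_c=\frac1{2\tau+1}\sum_{|y|\le\tau}|U\cap(U-c-y)|.
\]

\begin{lemma}\label{lem:bulk}
Let $u\ge h^{-1/100}$, $0\le\delta\le1/100$ and $\eta=\delta+h^{-1/10}$. Let $\mu$ be symmetric and spread, with $|c|>10wh$, $\mu(c)\ge wh^3/q$ and $r_c\ge u^2q/2$ on its support. Assume that $\mu(U-x)\le(1+\delta)u$ for all $x$, and that $\sum_c\mu(c)r_c\ge(1-\delta)u^2q$.

Then there are $O(\eta uq/w)$ disjoint rectangles of odd heights between $3$ and $h$ with the following properties. Each row is an interval of length $(1-O(1/h))w$ inside some $[x,x+w)$ with $x\in U$. If $N_c$ is the total number of steps equal to $c$, then
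\begin{equation}\label{eq:bulk}
wN_c\le(1+O(\eta))\,\mu(c)r_c/u,\qquad w\sum_cN_c\ge(1-O(\eta))uq.
\end{equation}

If also $\mu(U-x)\ge(1-\delta)u$ for all $x$, we may have equality in the first estimate, and $\xi(X)=O(\eta)$ for any $q^2$ given spread measures $\xi$. Here $X$ is the set of $z$ with $[z-w,z]\subseteq U$ that are not \emph{deep}. A point is deep if it lies in a row other than the first and last of its rectangle, at distance at least $w/h$ from both ends.
\end{lemma}

\begin{proof}
Cut $\Z_q$ into blocks of lengths between $wh$ and $2wh$. In the $i$th block choose a uniform point $\beta_i$ and a uniform \emph{layer} in $[h]$, independently. Lay intervals of length $w$ consecutively from $\beta_i$ for as long as they fit before $\beta_{i+1}$. Those starting in $U$ are the \emph{cells}, and they receive the layer of $\beta_i$.

A given $x\in U$ starts a cell of a given layer with probability $(1+O(1/h))/(wh)$, and this event depends on three consecutive blocks. Call a cell starting at $x$ and an element $c$ \emph{feasible} if a cell of the next layer starts within $\tau$ of $x+c$. Put $d_0=u(2\tau+1)/(wh)$. Since $\mu$ is spread, McDiarmid's inequality shows that the elements feasible for a given cell have mass at most $(1+O(\eta))d_0$. The same holds for the elements leading into a given cell. Likewise there are at most $(1+O(\eta))uq/w$ cells, and the number of feasible pairs with given $c$ and layer $i<h$ is $(1+O(1/h))(2\tau+1)r_c/(wh)^2$.

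Put $\Delta=h^{1/4}$, and keep each feasible pair independently with probability $\Delta\mu(c)/d_0$. Between consecutive layers this gives a bipartite multigraph of maximum degree at most $\Delta'=(1+O(\eta))\Delta$. It has $(1+O(\eta))\Delta\mu(c)r_c/(uwh)$ edges with step $c$. By K\"onig's theorem it splits into $\Delta'$ matchings. Choose one uniformly, independently for the $h-1$ pairs of layers.

The number of chosen edges with step $c$ is $(1+O(\eta))\mu(c)r_c/(uw)$. Indeed, each pair of layers contributes at most $O(\Delta/h)$ times the mean, and $\Delta\sqrt{\Lambda/h}=o(\eta)$. The chosen edges therefore split the cells into $O(\eta uq/w)$ paths. Drop the last cell of each path with an even number of cells, and then discard single cells. Along a path, the steps miss the starting points of the cells by at most $h\tau\le w/h$ in total. Trimming $w/h$ from both ends of the first cell thus gives a rectangle, and \eqref{eq:bulk} follows.

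Under the additional hypothesis, all degrees are at least $(1-O(\eta))\Delta$. So each cell is unmatched towards a given neighbouring layer with probability $O(\eta)$. Call a cell bad if it has no predecessor, no successor, or a successor without a successor. A cell outside the first layer and the last two is bad with probability $O(\eta)$, and this depends on three of the matchings. Also, each $\xi$ gives mass at most $2/h$ to each layer. It gives mass $O(1/h)$ to the points $z$ with $[z-w,z]\subseteq U$ that lie in no cell or within $4w/h$ of the end of one. McDiarmid's inequality over the matchings now gives $\xi(X)=O(\eta)$. In the same way, all but an $O(\eta)$ proportion of the chosen edges with step $c$ lead to a cell that has a successor, and these edges are not dropped.
\end{proof}

\section{Lists with no frequent length}\label{sec:spread}

We state the next result with a thickness parameter $f$ and a reserved interval $Y$, both of which are needed in Section~\ref{sec:layout}. On a first reading one may take $f=1$ and $Y=\varnothing$.

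\begin{proposition}\label{prop:spread}
There is an absolute constant $C_0$ such that the following holds for large primes $q$. Let $\Lambda=\log q$, $\kappa=\Lambda^{-C_0}$, let $f\ge1$ be an integer, and put $g=f^2$ and $V=f^3/\kappa$. Let $L$ be a list of size $q-1$, consisting of $m_g$ copies of $g$ and two lists $L_0,E$ that share no length and do not contain $g$. Let $\mu$ be the distribution of $L_0$, and let $Y$ be an interval containing $y$ of the $g$-edges. Assume the following.
\begin{enumerate}[label=(P\arabic*)]
\item Every length of $L_0$ exceeds $V$ and occurs at least $V$ times.
\item Every interval of length $|Y|+V$ has $\mu$-mass at most $\kappa$.
\item $y\le m_g$ and $|E|+m_g-y\le q/V$.
\item For some odd $j$ with $5\le j\le1000\Lambda$, there is a random tuple $(c_1,\ldots,c_j)$ with sum $g$ and $\Prb(c_i=c)\le10\mu(c)$ for all $i,c$. Each nonempty sum of fewer than $j$ consecutive entries lies in any given interval of length $V$ with probability at most $\kappa$.
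\end{enumerate}
Then $L$ is realizable.

Moreover, suppose that $f=\ell^7$ for an integer $\ell\ge\Lambda^4$. Then there are disjoint rectangles $Q_i+[0,\ell^3)$ outside $Y$, with heights between $\ell/2$ and $\ell^2$ and steps from $L_0$, whose columns are subpaths of the realization. They cover all but $q/\sqrt\ell$ vertices outside $Y$.
\end{proposition}

\begin{proof}
Choose $\Lambda\lll1/\rho\lll h\lll1/\kappa$. Put $w=f^3h^2$, and take an odd $\omega$ for which $W=(\omega+3)g$ is within a factor two of $wh$. We modify the cycle of $g$-edges.

\step{Step 1: prisms.}
Take a tuple as in (P4), with partial sums $s_0=0,\ldots,s_{j-1}$, and elements $d,b,e$ of the support of $\mu$. Put
\[
(\lambda_0,\ldots,\lambda_4)=(0,\ e,\ e+d,\ e+d+b,\ e+b),
\]
and suppose that the $5j$ points $s_i+\lambda_l$ are more than $W$ apart. Let $Q$ run through them, forwards along the tuple at level $\lambda_0$, backwards at level $\lambda_1$, and so on.

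Put $v_{i+jt}=s_i+(t+1)g$ for $0\le i<j$, and consider the path $0,v_0,v_1,\ldots,v_{j(\omega-1)}=\omega g$. Replace each edge $v_{2i}v_{2i+1}$ by a \emph{detour}, which climbs from $v_{2i}$ through all the levels, crosses, and descends to $v_{2i+1}$. A detour of type I climbs in the order $\lambda_1,\lambda_2,\lambda_3,\lambda_4$, and one of type II in the order $\lambda_1,\lambda_4,\lambda_3,\lambda_2$. We obtain a filling. Changing a detour from type I to type II replaces two $d$-edges by two $b$-edges.

Group the detours into \emph{periods} of $j$ consecutive ones. The last two in a period are its \emph{toggles}. The very last has type II, and all the others have type I. The path
\[
v_{2jt}+\lambda_4,\ \ldots,\ v_{2jt+j}+\lambda_4
\]
is the \emph{plug} of the period, and it runs from some vertex $z$ to $z+g$. Its vertices can be freed by letting the first $(j+1)/2$ detours turn at level $\lambda_3$. The plug can then replace any $g$-edge $\{x,x+g\}$ of the path, by means of the edges $\{x,z\}$ and $\{x+g,z+g\}$. This \emph{use} of the plug adds one copy of each $c_i$ and two copies of $z-x$, and removes $j+1$ copies of $d$ and one copy of $g$.

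A \emph{prism} consists of the translates of this filled rectangle by $0,\ldots,g-1$. It occupies $5j$ intervals of length $W$, and has at least $W/3$ toggles of each type. Its fillings use each length of $L_0$ an even number of times.

\step{Step 2: tiles.}
Put $\sigma=jW\Lambda/\rho$. Give each length $c$ of $L_0$ a set of $\lfloor m_c/\sigma\rfloor$ \emph{tokens}, and label all the tokens by $\Z_n$. Make one \emph{tile} for each $i\in\Z_n$ and each integer $0\le t\le\log_2q$, and number the tiles $1,\ldots,N$.

The $r$th tile has two prisms, with tuples $T_{r-1}$ and $T_r$. They have the same $b$ and $e$, and their elements $d$ are the lengths of the tokens $i$ and $i+2^t$. The tile also has one $g$-edge $\{x,x+g\}$, its \emph{socket}, and the first plugs of its prisms start at $x+b_1$ and $x+b_2$.

Choose the tuples $T_0,\ldots,T_N$ independently, each conditioned on the separation requirements that involve only it and the prescribed elements $d$. Then choose $b,e,b_1,b_2$ from $\mu$, conditioned on the remaining separation and disjointness requirements. By (P1), (P2) and (P4), each condition holds with probability $1-O(j^2\kappa)$. By Chernoff's inequality, we may assume that the prisms contain $O(\rho m_c)$ edges of each length $c$ of $L_0$. Their total size is $\Theta(\rho q)$.

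\step{Step 3: exceptional lengths.}
Let $E'$ consist of $E$ and one copy of each length that has odd multiplicity in $L_0$. Then $|E'|\le2q/V$. Write its entries as $\pm\bar cg$ with $2\le\bar c\le q/2$. Among any $4\lceil\log_2q\rceil$ entries there are two distinct subsets of half that size with equal sums of $\bar c+2$ modulo $q$. So all but $O(\Lambda)$ entries split into groups of even size $t=O(\Lambda)$ satisfying $\sum_i\epsilon_i(\bar c_i+2)\equiv0$, for suitable signs $\epsilon_i$.

For such a group, form the closed walk whose steps, for $i=1,\ldots,t$, are
\[
\epsilon_ig\ \text{(deleted)},\qquad \epsilon_i\bar c_ig\ \text{(added)},\qquad \epsilon_ig\ \text{(deleted)},\qquad b_i\ \text{(added)},
\]
where $b_{i+t/2}=-b_i$. For each deleted edge, name the two switches with shift $d$ on its two neighbouring $g$-edges. Choose $b_1,\ldots,b_{t/2},d$ from $\mu$.

Deleted edges with the same index are at least three steps of $g$ apart. Those with different indices are separated by a sum in which some $b_i$ does not cancel. So with probability $1-O(\Lambda^2\kappa)$ all deleted edges are at least three steps apart, and their translates by $d$ are at least ten steps from all of them. Condition on this. We obtain a patch, since the ends of each deleted edge are linked through its translate by $d$.

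The remaining $t$ entries are inserted by an open walk of the same form. It uses an even number $t'\in\{t-1,t\}$ of the steps $b_i$, now with $b_{i+t'/2}=b_i$, and it ends with a deleted edge. It creates two vertices of degree one. By Chernoff's inequality, the steps $b_i$ and the switches of all these walks use at most $\rho^2m_c$ further copies of each length $c$ of $L_0$, and always an even number.

\step{Step 4: a first Hamilton path.}
Place the tiles and the walks, the latter together with the vertices needed for their switches, as in Lemma~\ref{lem:place}. Let $\Pi$ be the set of starting points of plugs, omitting the first period of each prism. Let $\partial$ be the set of points within $3w$ of an end of $Y$ or of a placed interval. Let $U$ be the set of $x$ for which $[x,x+w)$ avoids $Y$ and all placed intervals. Lemma~\ref{lem:place} gives constants $u=1-\Theta(\rho)$ and $\pi=\Theta(\rho/j)$ such that, for all $x$,
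\[
\mu(U-x)=u+O(\Lambda\rho^2),\qquad \mu(\Pi-x)\ge\pi,\qquad \mu(\partial-x)\le\rho^4.
\]
Also $|\Pi|=O(\pi q)$.

Let $m_c'=(1-O(\rho))m_c$ be the number of copies of $c$ not used in the prisms. Let $\mu'$ be the symmetric probability measure proportional to $m_c'/r_c$. Then $\mu'=(1+O(\rho))\mu$ pointwise, so $\mu'(U-x)=u+O(\Lambda\rho^2)$ as well. Apply Lemma~\ref{lem:bulk} to $\mu'$, with $\eta=O(\Lambda\rho^2)$. For the measures $\xi$, take the translates of $\mu$ and of the uniform measure on $\Pi^+$. Here a superscript $+$ denotes enlargement by $[-f,f]$.

Split each resulting rectangle into $g$ rectangles whose rows have difference $g$, and fill these with snakes. Lemmas~\ref{lem:merge} and~\ref{lem:frame} give a Hamilton path. It contains $E$ exactly, and it has $m_c+O(\eta m_c)$ edges of each length $c$ of $L_0$. The latter number has the same parity as $m_c$.

Because the heights are at most $h$, at least $q/(2h)$ of its $g$-edges lie outside $Y$. Set aside $m_g-y$ of them, other than sockets, to remain in the path. Let $X_0$ be the set of starting points of the other $g$-edges outside $Y$, again excluding sockets. Then $X_0^+\subseteq X\cup\partial$, so for all $x$,
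\begin{equation}\label{eq:sparse}
\mu(X_0^+-x)=O(\eta),\qquad |X_0^+\cap(\Pi^+-x)|=O(\eta\pi q).
\end{equation}

\step{Step 5: removing the surplus $g$-edges.}
Cut $\Z_q$ into intervals of length about $f$. Independently, each of them picks at most one element $b$. It picks $b$ with probability $\Lambda^2\mu(b)/\pi$ if it meets $\Pi\cap(X_0+b)$, and never otherwise. By \eqref{eq:sparse}, these probabilities have sum $O(\Lambda^2\eta/\pi)<1$.

A plug starting at $z\in\Pi$ is \emph{offered} to $z-b$ if its interval picks $b$. Each $x\in X_0$ receives no offer with probability at most $e^{-\Lambda^2}$. Let each $x$ use the offered plug with the least $b$, in a fixed order.

By the second estimate in \eqref{eq:sparse}, the connecting edges use $O(\Lambda^2\eta m_c)$ copies of each length $c$. Each plug is offered with probability $O(\Lambda^2\eta/\pi)$, so the other effects of these uses change the count of $c$ by $O(\Lambda^2\eta\rho m_c/\pi)$. Both bounds hold by Chernoff's inequality.

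Now, for $r=1,\ldots,N$ in turn, replace the $r$th socket by one of its two plugs, so that the tuple $T_{r-1}$ is used an even number of times in all. The path now has exactly $m_g$ edges of length $g$. For $c$ in $L_0$, it has $m_c+e_c$ edges of length $c$, where
\[
|e_c|\le\Lambda^{O(1)}\rho^2m_c,\qquad\sum_ce_c=0.
\]
Only uses of plugs affect parities. Since $j$ is odd and $\sum e_c=0$, the tuple $T_N$ is also used an even number of times. So every $e_c$ is even.

\step{Step 6: correcting the counts.}
Changing $t$ toggles in each prism of a tile, in opposite directions, converts $2t$ edges of one of its token lengths into the other. This is possible in either direction for $t\le W/3$. Share $e_c/2$ evenly, in integers, among the tokens of $c$. Each share has absolute value less than $W/6$.

Let $A\subseteq\Z_n$ with $|A|\le n/2$. By averaging, $|(A+z)\setminus A|\ge|A|/2$ for some $z$. Writing $z$ in binary gives $\sum_t|(A+2^t)\setminus A|\ge|A|/2$. So at least $|A|/2$ tiles join $A$ to its complement. By the max-flow min-cut theorem, an integer flow with capacities $W/3$ cancels all the shares. The corresponding toggles, changed period by period and within a period in order of translation, give a realization of $L$.

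\step{Step 7: the rectangles.}
Before Step 5, the fillings come in families of $g$ consecutive translates, and the rest of the path outside $Y$ consists mostly of $O(q/w)$ intervals filled with $g$-edges. Cut these into rectangles of width $\ell^3$ and height between $\ell$ and $2\ell$, cutting prisms only between periods. This omits $O(q\ell/f)$ vertices.

The set $X_0$ is a union of $O(q/f)$ intervals, and so are the sets on which the offers are constant. Hence the assignment of plugs is a translation on each of $O(q/f)$ intervals. The sets of used plugs and of changed toggles likewise consist of $O(q/f)$ intervals. Discard every rectangle that contains an end of one of these intervals or a $g$-edge that was set aside. In each remaining rectangle, Steps 5 and 6 alter all columns in the same way. The new columns are disjoint translates of one path, so they form a rectangle, of height between $\ell/2$ and $2(j+2)\ell$. The uncovered vertices, including the plugs inserted between rectangles, number $O(jq/\ell+j\ell^4q/f)\le q/\sqrt\ell$.
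\end{proof}

\begin{corollary}\label{cor:light}
There is an absolute constant $C_1$ such that, for large $p$, a list is realizable if $k$ and all multiplicities are at most $p/\Lambda^{C_1}$.
\end{corollary}

\begin{proof}
Take $f=1$, $Y=\varnothing$ and $C_1=3C_0$, so that $V=1/\kappa$. Let $\mu$ be the distribution of the entries of multiplicity at least $V$. Then $\|\mu\|_\infty\le\kappa^3$.

Put $u_t=\mu^{*2t}(0)=p^{-1}\sum_\xi\widehat\mu(\xi)^{2t}$. This sequence is decreasing, log-convex and at least $1/p$, and $\|\mu^{*t}\|_\infty\le u_{\lfloor t/2\rfloor}$. Choose $2\le n\le\log_2p+3$ with $u_{n+1}\ge u_{n-1}/4$, and put $j=2n+1$. Since $u_{n+1}=\sum_c\mu(c)\mu^{*j}(c)$, some $g\ne0$ satisfies $\mu^{*j}(g)\ge u_{n+1}$. Dilate so that $g=1$.

Take $j$ independent samples from $\mu$, conditioned on having sum $1$. Each has law at most $\mu u_n/u_{n+1}\le4\mu$. For $2\le t\le j-2$, log-convexity shows that a sum of $t$ of them takes any given value with probability at most
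\[
u_{\lfloor t/2\rfloor}u_{\lfloor(j-t)/2\rfloor}/u_{n+1}\le u_1u_{n-1}/u_{n+1}\le4\kappa^3.
\]
The same bound holds for $t=1$ and $t=j-1$.

Let $L_0$ consist of the entries that exceed $V$ and have multiplicity at least $V$. Only $2\kappa^2p$ entries are left out. Conditioning the tuple to lie in $\pm L_0$ has negligible cost, and (P1)--(P4) follow.
\end{proof}

\section{Equidistribution and lifting}\label{sec:layout}

We now arrange the frequent lengths. The first lemma uses the argument with dissociated sets and Riesz products from Chang's theorem~\cite{Ch}. A decomposition of a similar kind was applied to Graham's problem in~\cite{BK}. Write $e_p(x)=e^{2\pi ix/p}$.

\begin{lemma}\label{lem:equi}
Let $H,Q$ be fixed powers of $\Lambda$, and put $\epsilon=\Lambda^{-1/6}$. Let $\nu$ be a probability measure on $\Z_p$ whose nonzero weights are at least $1/H$, and let $|B_0|\le3$. There are $\theta\ne0$ and $B\supseteq B_0$ such that $|\theta b|\le p/Q$ for $b\in B$, and
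\[
\Bigl|\sum_{c\notin B}\nu(c)e_p(\xi\theta c)\Bigr|\le3\epsilon\sum_{c\notin B}\nu(c)\qquad(1\le\xi\le Q).
\]
\end{lemma}

\begin{proof}
Let $\langle\Gamma\rangle_N$ be the set of integer combinations of $\Gamma$ with coefficients in $[-N,N]$. We maintain $B\subseteq\langle\Gamma\rangle_N$, starting with $B=\Gamma=B_0$ and $N=1$; we may assume $B_0\ne\varnothing$. Put $n=QN|\Gamma|$, $r=\lceil\Lambda\rceil$ and $d=\epsilon^{-3}$. Call a set \emph{$\xi$-free} if no nontrivial combination $z$ of its elements with coefficients $0,\pm1$ has $\xi z\in\langle\Gamma\rangle_{rn}$.

Let $\nu'$ be the restriction of $\nu$ to the complement of $B$. For each $\xi$, subtract from $\nu'$ the largest possible multiple of the indicator of a $\xi$-free $d$-set in its support, and repeat. This ends after at most $H$ steps.

Suppose that, for some $\xi$, the remainder has mass more than $\epsilon\|\nu'\|_1$. Let $F$ be a maximal $\xi$-free subset of its support, so $|F|<d$. Add this support to $B$, replace $\Gamma$ by $\xi^{-1}\Gamma\cup F$ and $N$ by $Qrn$, and start again. There are $O(\epsilon^{-1}\log\Lambda)$ such rounds. At the end $|\Gamma|\log(2rn)=O(\epsilon^{-5}\log^3\Lambda)\le\Lambda/2$, and all remainders are small.

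Put $K(x)=|n^{-1}\sum_{i<n}e_p(ix)|^{2r}$, and choose $\theta$ with probability proportional to $\prod_{\gamma\in\Gamma}K(\theta\gamma)$. The coefficients of $K$ are nonnegative, and its constant term is at least $1/(2rn)$. So the total weight is at least $p(2rn)^{-|\Gamma|}\ge\sqrt p$. Since $K(x)\le4^{-r}<1/p$ when $|x|\ge p/n$, with high probability $\theta\ne0$ and $|\theta\gamma|\le p/n$ for all $\gamma$. This gives $|\theta b|\le p/Q$ on $B$.

Let $F$ be a $\xi$-free $d$-set, let $|\zeta|=1$, and put $y_c=\operatorname{Re}(\zeta e_p(\xi\theta c))$. The Fourier support of the law of $\theta$ lies in $\langle\Gamma\rangle_{rn}$. Hence $\mathbb E\prod_{c\in F}(1+ty_c)=1$ for every real $t$, and so $\mathbb E\exp(t\sum y_c)\le(\cosh t)^d$. It follows that $|\sum_{c\in F}e_p(\xi\theta c)|\le2\epsilon d$ except with probability $4e^{-\epsilon^2d/2}$. A union bound over the at most $QH$ subtracted sets completes the proof.
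\end{proof}

\begin{proposition}\label{prop:layout}
Let $H\lll N$. Let $\nu$ be a probability measure on the lengths with nonzero weights at least $1/H$, and let $B_0\ni a$ be a set of at most three lengths in its support. After a dilation, the support splits into \emph{small} lengths, which are at most $p/N$ and include $B_0$, and \emph{large} lengths, each of weight $o(1)$, so that the following holds.

Let $\nu^*$ be obtained from $\nu$ by lowering the weight of $a$ by at most half and normalizing. Put $T=N\max B_0$. Then there are pairwise disjoint sets of two kinds:
\begin{enumerate}[label=(\roman*)]
\item rectangles of height at least $N$, whose steps are large and whose rows are intervals of length at least $NT$, and whose columns together contain $\nu^*(c)p+O(p/N)$ edges of each large length $c$;
\item for each small $c$, a set $I_c$ of size $\nu^*(c)p+O(p/N)$, which is a union of intervals of length at least $N(T+c)$.
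\end{enumerate}
\end{proposition}

\begin{proof}
Choose $N\lll\ell\lll q\lll Q$ with $q$ prime, apply Lemma~\ref{lem:equi}, and dilate by $\theta$. If $\nu$ is supported on $B$, cut $\Z_p$ into intervals of the required sizes. Otherwise let $\nu'$ be $\nu$ conditioned on the complement of $B$. Majorizing by a Fej\'er kernel shows that every interval of length $xp$ has $\nu'$-mass $O(x+\epsilon)$.

We apply Proposition~\ref{prop:spread} in $\Z_q$ with $f=\ell^7$. Note that there $\kappa=(\log q)^{-C_0}$, which is much larger than $\epsilon$. Call a length large if it is not in $B$ and exceeds $(V+2)p/q$. The small lengths outside $B$ have $\nu'$-mass $\sigma=O(\epsilon)$. For each large $c$, put $n_c=\lfloor cq/p\rfloor$, and let $L_0$ contain $\lfloor q\nu'(c)/2\rfloor$ copies of each of $n_c$ and $n_c+1$. Let $E=\varnothing$, let the remaining entries equal $g$, and let $|Y|=\lfloor\sigma q\rfloor$. Then (P1)--(P3) hold.

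For $1\le\xi\le q/20$, Lemma~\ref{lem:equi} gives $|\widehat\mu(\xi)|\le\pi/10+o(1)$. For $q/20\le\xi\le q/2$, the pairing of $n_c$ with $n_c+1$ gives $|\widehat\mu(\xi)|\le\cos(\pi/20)<0.99$. Take $j$ odd and close to $600\log q$. Then $\mu^{*t}=(1+o(1))/q$ everywhere for $t\ge(j-1)/2$. So, conditioned on sum $g$, any $(j+1)/2$ of $j$ independent samples have joint law at most twice the product law. This gives (P4), since a longer sum is $g$ minus a shorter one.

Lift the resulting rectangles by sending $x\in\Z_q$ to the interval $[xp/q,(x+1)p/q)$. Replace each step $\pm n_c$ or $\pm(n_c+1)$ by $\pm c$. When several lengths $c$ are eligible, share the steps among them in the proportions used to define $L_0$. Each replacement causes an error of at most $p/q$, and the heights are at most $\ell^2$. Trimming an $O(1/\ell)$ proportion from each row therefore gives disjoint rectangles in $\Z_p$. They contain $\nu'(c)p+O(p/\sqrt\ell)$ edges of each large length $c$.

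Let $\alpha$ be the $\nu^*$-mass outside $B$, so $1/H\le\alpha\le1-1/(2H)$. Keep an initial $\alpha$ proportion of each row and of the lift of $Y$. Divide the kept part of $Y$ among the small lengths outside $B$. Divide each freed interval among the lengths in $B$. Both divisions are in proportion to $\nu^*$. The choice of $q$ and $Q$ gives the stated lower bounds on the intervals.
\end{proof}

\section{Lists with a frequent length}\label{sec:heavy}

\begin{proposition}\label{prop:heavy}
For every $C_1$ there is $C_2$ such that, for large $p$, a list is realizable if some multiplicity is at least $p/\Lambda^{C_1}$ and $k\le p/\Lambda^{C_2}$.
\end{proposition}

Small lengths raise a parity problem. A long stretch of $1$-edges crosses each cut once, while a long stretch of $2$-edges crosses it twice, so neither can simply replace the other. We overcome this by mixing lengths, by treating two stretches together, or by using an end of the path.

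\subsection{Changing one length into another}

\begin{lemma}\label{lem:pattern}
Let $b\ne c$ be lengths, with $b/c=n/t$ in lowest terms. Let $P$ be a Hamilton path and $U\subseteq[0,p)$. Call $x\in U$ \emph{regular} if the integers $x+ib+i'c$ with $|i|,|i'|\le1$ lie in $U$, and the $b$-edges among them lie in $P$. Suppose that $z$ points of $U$ are not regular.

Then switches inside $U$ turn $b$-edges into $c$-edges, keep a Hamilton path, and leave at most $\theta|U|+O(z)$ of the $b$-edges in $U$. We may take $\theta=0$ if $n,t$ are odd, and $\theta=1/t$ in every case. We may also take $\theta=1/n$ if $n\ge3$ is odd, $\theta=2/n$ if $n$ is even, and $\theta=1/3$ if $(n,t)=(1,2)$.
\end{lemma}

\begin{proof}
Working in each residue class modulo $\gcd(b,c)$, we may take $b=n$ and $c=t$. We describe periodic sets of $x\in\Z$ at which to switch $\{x,x+n\}$ with shift $t$. In each pattern the switches are edge-disjoint.

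If $n,t$ are odd, take all even $x$. Every vertex then has the neighbours $x\pm t$.

If $n+t$ is odd, choose an odd $v$ with $vn\equiv t+1\pmod{2t}$, and take $x$ when $vx+\phi$ lies in $[0,t)$ modulo $2t$. Every $n$-edge is switched. For a random $\phi$, a vertex has the neighbours $x\pm t$ with probability $1-1/t$, and otherwise it lies in a cycle of length two. So cycles have density $1/(2t)$.

If $n\ge3$, let $h$ be the largest odd number not exceeding $n$. Write $x=rt+in$ with $0\le r<n$, and take $x$ when $r\le h-2$ and $r+i$ is even. The rows $r<h$ become one infinite snake. There are no cycles, and $n$-edges have density $1/n$ or $2/n$.

If $(n,t)=(1,2)$, take $x\equiv0\pmod3$. This gives the path $\ldots,0,2,1,3,5,4,6,\ldots$.

Choose a translate of the pattern, or a value of $\phi$, that does no worse than average on $U$. Perform those of its switches that lie in $P[U]$. Each cycle created is a cycle of the pattern or contains a point that is not regular. The reverse switches link all vertices, so Lemma~\ref{lem:merge} restores a Hamilton path at the cost of two $b$-edges per cycle.
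\end{proof}

\begin{lemma}\label{lem:double}
Let $n,t$ be distinct coprime positive integers, and let $J$ be a progression with difference $e$ and at least $100(n+t)^2$ terms. Suppose that $J+d$ is disjoint from $J$, and that the Hamilton path $P$ contains all $ne$-edges along both. A patch on $J\cup(J+d)$ turns all but $O((n+t)^2)$ of them into $te$-edges, and adds $O(n+t)$ edges of length $|d|$. Every count changes by an even number.
\end{lemma}

\begin{proof}
Take $e=1$, and let $J'=[x,x']$ be $J$ without $10(n+t)^2$ terms at each end. Delete the $n$-edges meeting $J'$ and add the $t$-edges inside $J'$. Do the same in $J+d$. Join each vertex $z\in J$ that now has degree one to $z+d$.

Inside $J'$, name one switch of $t$-edges with shift $n$ for each residue modulo $t$. In each of the two margins, name one switch of $n$-edges with shift $t$ for each residue modulo $n$. There is room to make these edge-disjoint. Since $\gcd(n,t)=1$, each of the three parts is then linked, together with its translate by $d$. The switches formed by the $d$-edges at $x-n,x$ and at $x',x'+n$ link the three parts.
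\end{proof}

\subsection{The initial path}
A \emph{spare pair of length $c$} is a set of \emph{protected} edges of a Hamilton path with the following property. In every Hamilton path that contains them and has the same ends, two protected $1$-edges can be exchanged for two $c$-edges. Recall that $s=(p-1)/2$.

\begin{lemma}\label{lem:start}
Let $S\subseteq[2,s]$. There is a Hamilton path that uses each length of $S$ once, has any one of the following features, and otherwise consists of $1$-edges.
\begin{enumerate}[label=(\alph*)]
\item It has a spare pair of a prescribed length $c\ge2$, with $O(1)$ protected edges. If $c=s$, we assume $s\notin S$.
\item Given $1\le m\le0.24p$ and assuming $s\notin S$, it has $m$ or $m-1$ edges of length $s$, and a spare pair of length $s$. Whether or not this pair is used, one more protected $1$-edge can then be exchanged for an $s$-edge.
\item Given $m\le0.31p$, it has $m$ further $2$-edges and a spare pair of length $2$.
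\end{enumerate}
In (b) and (c), the protected edges lie in a set $Y$ of size $m+O(1)$. In (b) the dilate $2\cdot Y$ is an interval, and in (c) the set $Y$ is an interval. In all cases the path contains all but $O(|S|+1)$ of the $1$-edges outside $Y$.
\end{lemma}

\begin{proof}
Start with $0,1,\ldots,p-1$. A \emph{rotation} joins the first vertex to a vertex $u$ and deletes the edge entering $u$. Suppose that the path begins with a run of at least $c\ge2$ edges of length $1$. Rotating with length $c$ along this run gives a path that begins with a run of $c-1$ such edges, and changes nothing beyond $u$. So the lengths of $S$ can be inserted in decreasing order, inside $[0,\max S]$. We call this the \emph{spiral}.

We also use a \emph{double rotation}. Suppose that the path begins with $z,z+1,\ldots,z+\delta$ and later traverses $u-1,u$ in this order. Delete $\{z+\delta-1,z+\delta\}$ and $\{u-1,u\}$, and add $\{z,u\}$ and $\{z+\delta-1,u-1\}$. The new edges have differences $u-z$ and $u-z-\delta$. The new path starts at $z+\delta$, and only $[z,z+\delta-1]$ has been reversed.

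For (a), insert the spiral and then work from the other end, reflecting coordinates so that the path begins $z,z+1,z+2$. Protect these two edges and $\{z+c,z+c+1\}$, which the spiral has not touched. If the last edge is traversed upwards, switch it with $\{z,z+1\}$; when $c=s$, use instead the double rotation with $\delta=1$ and $u=z+s+1$. If it is traversed downwards, rotate to $z+c$ and then to $z+1$. Either way we gain two $c$-edges.

For (c), insert the spiral and rotate $m$ times with length $2$ at the other end. In reflected coordinates, the $i$th rotation replaces $\{i,i+1\}$ by $\{i-1,i+1\}$. Two more such rotations give the spare pair.

For (b), put $y=\lceil m/2\rceil+6$ and $Y=[s-y,s]\cup[2s-y,2s]$. We first insert $S$ without disturbing $Y$. Write $S=\{c_1>\cdots>c_r\}$, put $c_0=s$ and $c_{r+1}=0$, and let $g_l=c_{l-1}-c_l$. Let $i$ be least with $g_i+g_{i-2}+\cdots>y$.

For $l=i-1,i-3,\ldots$, taken in increasing order, make a double rotation with differences $p-c_l$ and $p-c_{l-1}$, so that $\delta=g_l$. These insert $c_1,\ldots,c_{i-1}$, and possibly one copy of $s$. The first vertex advances to $z=g_{i-1}+g_{i-3}+\cdots\le y$. Since $c_{i-1}\ge s-2y$, the vertices $u$ increase within $[s+2,s+1+3y]$, which misses $Y$. Now $z+c_i<s-y$, so a spiral inserts the rest of $S$.

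Both intervals of $Y$ are still traversed upwards. Starting from the end $2s$, double rotations with $\delta=1$ insert pairs of $s$-edges, each consuming one edge of each interval. Stop at a total of $m$ or $m-1$, and protect the rest of $Y$. The spare pair is obtained as in (a). Afterwards the path still begins with a protected run, at a vertex $z'$ in reflected coordinates, and both edges at $z'+s+1$ are protected $1$-edges. Rotating to that vertex gives the last assertion.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:heavy}}
We use the fact that any three points of $\Z_p$ lie in an interval of length $2p/3$. So a fixed triple has at least $0.02p$ translates inside any interval of length $0.69p-O(1)$, and at least $0.08p$ inside one of length $0.75p$.

\step{Step 0: a special case.}
Suppose that some length $c$ satisfies
\begin{equation}\label{eq:special}
m_c<0.24p\qquad\text{and}\qquad m_c+m_{2c}\ge0.99p.
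\end{equation}
Dilate so that $2c$ becomes $1$ and $c$ becomes $s$. Let $S$ be the set of lengths other than $1$ of odd multiplicity.

If $m_s\ge3$, apply Lemma~\ref{lem:start}(b) to $S\setminus\{s\}$ with $m=m_s-2$. If $m_s\le2$, apply Lemma~\ref{lem:start}(a), with a spare pair of length $s$ when $m_s=2$, and otherwise of any length that has a positive deficit. Set aside one $s$ for the final exchange if its deficit is odd, and set aside the spare pair if the total deficit is then $2$ modulo $4$. Lemma~\ref{lem:finish} inserts everything else, since $6N<0.07p$. From now on, assume that no length satisfies \eqref{eq:special}.

\step{Step 1: heavy lengths.}
Let $a$ be a most frequent length and put $D=\Lambda^{C_1}$, so that $m_a\ge p/D$. Choose
\[
D\lll H_1\lll H_2\lll h\lll w\lll\ell'\lll H'\lll\ell''\lll H''\lll N\lll\Lambda^{C_2}.
\]
The \emph{complexity} of $c$ over $b$ is the least value of $\max\{|n|,|t|\}$ over the nontrivial relations $nc=tb$ in $\Z_p$. It is symmetric and submultiplicative, and at most $H^2$ lengths have complexity at most $H$ over a given one.

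Among the lengths $c$ with $m_c\ge p/H_2^3$ and $a=\pm nc$ for some $1\le n\le H_2$, let $c_0$ have the largest $n$. There are two cases.
\begin{itemize}
\item Some length $d_0$ of multiplicity at least $p/H'$ is not $\pm ic_0$ for any $i\le\ell''^2$. Then put $(\ell,H)=(\ell'',H'')$.
\item There is no such length. Then put $(\ell,H)=(\ell',H')$. We call this the \emph{unit case}.
\end{itemize}
A length is \emph{heavy} if its multiplicity is at least $p/H$, and \emph{light} otherwise. Let $\lambda p$ be the number of light entries. In the first case, dilate as in Proposition~\ref{prop:layout}, applied to the heavy entries with $B_0=\{a,c_0,d_0\}$. In the unit case, dilate so that $c_0=1$, and call all heavy lengths small. Small lengths are now regarded as positive integers.

\step{Step 2: hosts and guests.}
For $i=1,2$, let $\cR_i$ be the set of small lengths with complexity at most $H_i$ over $a$ and multiplicity at least $p/H_i^3$. Call a member of $\cR_2$ \emph{odd} if its $2$-adic valuation is the least occurring in $\cR_2$, and \emph{even} otherwise. We choose a set $\cR$, divide it into \emph{hosts} and \emph{guests}, and pick a host $a^*$ as the \emph{base}.

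If all members of $\cR_1$ are of the same kind, put
\[
\cR=\cR_1,\qquad a^*=a,\qquad K=H_1,\qquad\varrho=1/(100D).
\]
There are then no guests. Otherwise put
\[
\cR=\cR_2,\qquad K=H_2/(2H_1^5),\qquad\varrho=1/(100H_1^3).
\]
In either case put $\gamma=\varrho^4$.

In the second case, let $M_o$ and $M_e$ be the numbers of odd and even entries. The hosts are the odd lengths if $M_e\le1.9M_o$, and the even lengths otherwise. Take the base in $\cR_1$. Assign the guest entries to hosts, so that an odd host $b$ receives at most $1.9m_b$ and an even host $b$ at most $0.9m_b$, and so that no guest $c$ is assigned to $2c$.

By Hall's theorem this can fail only if the hosts are even and some guest $c$ has $m_c>0.9(M_e-m_{2c})$. Since $M_o<0.53M_e$, we then have $m_{2c}\ge0.4M_e$, and all other guests can be assigned to $2c$. We deal with $c$ by the first of the following rules that applies.
\begin{enumerate}[label=(E\arabic*)]
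\item If $c$ has complexity more than $H_1^4$ over $a^*$, assign it to $a^*$, outside the quota.
\item Suppose that one of $a,c_0,d_0$ is not an integer multiple of $c$, or is $ic$ with $i>\ell^2$. Call it the \emph{twin}, and allow $c$ to be assigned to $2c$. The quotas can then be met.
\end{enumerate}
If neither rule applies, then $c$ divides $a$ and $c_0$, so $c=c_0$ by the choice of $c_0$. We are therefore in the unit case, $c=1$, and $a\le H_1^5$.
\begin{enumerate}[label=(E\arabic*),resume]
\item If $\lambda>\varrho^5$, the length $1$ will be placed together with the light lengths.
\item If $m_1<0.24p$, take $a^*=2$. We will place $m=\lfloor(1-\gamma/1000)m_1\rfloor$ copies of $1$, or one fewer, by Lemma~\ref{lem:start}(b).
\item Otherwise take $a^*=1$, and let the odd lengths be the hosts. We will place $m=\lceil M_e-1.9M_o\rceil$ copies of $2$ by Lemma~\ref{lem:start}(c), and assign the other even entries within the quotas.
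\end{enumerate}
In (E5) we have $m\le0.76p-1.9\cdot0.24p+1<0.31p$. Also $m_2-m\ge0.18p$, since $M_e-m_2<m_1/0.9$.

In all cases $m_{a^*}\ge100\varrho p$ and $K\ge\varrho^{-100}$. The small lengths outside $\cR$ with complexity at most $K$ over $a^*$ account for at most $p/K$ entries. From now on, $s$ denotes the length of $a^*/2$.

Apply Lemma~\ref{lem:start}, in coordinates where $a^*=1$, so that all deficits other than that of the base become even, except possibly that of $s$ in (E4). Outside (E4) and (E5), use part (a), with a spare pair of the most frequent length other than $a^*$ and $s$. Let $p'$ be the number of \emph{available} vertices, namely those outside $Y$. In (E4) and (E5) they form an interval of length at least $0.69p-O(1)$, and otherwise $p'=p$. Protected edges are never used below. The $O(k)$ missing base edges have a negligible effect on all our estimates.

\step{Step 3: regions and chunks.}
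Let $M$ be the number of heavy entries, not counting those covered by (E3), (E4) or the $m$ copies in (E5). Apply Proposition~\ref{prop:layout} after lowering $m_a$ by $\varrho p$. In the unit case, simply cut up the available interval. We measure sizes on the scale where the available set has size $M-\varrho p$, so that $I_c$ has size about $m_c$ for $c\ne a$.

Pool the space of the lengths in $\cR$ and cut it into new \emph{regions}. If $x$ copies of a guest are assigned to a host, this pair gets a region of size $x+x'$. Here $x'=x/1.95$ for an odd host, $x'=x/0.95$ for an even host, and $x'=4x/H_1^4$ in (E1). Each host $b$ gets a region of size $m_b-\sum x'\ge m_b/50$. The region of the base is smaller by $\varrho p$. If $s$ is a host, move a further $2\gamma p$ from the region of the base to that of $s$. The sets $I_c$ with $c\notin\cR$ are also regions.

Cut the rectangles of Proposition~\ref{prop:layout} into \emph{chunks}. These are rectangles of odd height about $\ell$, whose rows are progressions with difference $a^*$ and about $\ell$ terms. We also cut each region into chunks, of size at most $\ell^{25}$. At most eight differences are relevant to a region in Step 4: the base, host, guest, two shifts $d$, two greatest common divisors, and, in (E3), the unit. We arrange that only $O(p/\ell^3)$ edges with these differences are cut.

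To do this, grow a ball in the graph formed by the relevant edges on the remaining vertices. Stop when the next layer is at most $\ell^{-3}$ times the ball, and remove the ball as a chunk. This happens at radius at most $2\ell^3\Lambda$, and balls of radius $r$ have at most $(2r+1)^8$ points.

Label the chunks independently. A chunk is \emph{kept} with probability $(1-\gamma)(M-\varrho p)/p'$, and \emph{reserved} with probability $\varrho$. It is \emph{light} with probability $u$, where $u=0$ if $\lambda\le\varrho^5$, $u=(1-\gamma/2)\lambda+m_1/p$ in (E3), and $u=(1-\gamma)\lambda$ otherwise. Any other chunk is left alone. All counts that we need are concentrated, since chunks have polylogarithmic size. In particular, a region of size $x$ has about $(1-\gamma)x$ vertices in kept chunks.

\step{Step 4: the kept chunks.}
Fill each kept rectangle with a snake, by Lemma~\ref{lem:frame}. For a small $c\notin\cR$ of complexity more than $K$ over $a^*$, apply Lemma~\ref{lem:pattern} with $\theta\le2/K$ to the kept chunks of $I_c$.

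In the regions belonging to a host $b\ne a^*$, with or without a guest, turn base edges into $b$-edges as follows. If the hosts are odd, use Lemma~\ref{lem:pattern} with $\theta=0$. If they are even, let $d$ be an odd member of $\cR_2$ and put $e=\gcd(a^*,b)$. Then $d$ has even order modulo $e$, so the residue classes modulo $e$ split into pairs differing by $d$. Cut these pairs into progressions $J,J+d$ with $\ell$ terms. Apply Lemma~\ref{lem:double} to each pair of progressions lying in one kept chunk. In both cases at most $H_2^{O(1)}p/\ell$ vertices fail to have two $b$-edges.

Next, turn host edges into guest edges. Lemma~\ref{lem:pattern} applies with $\theta\le1/3$ for an odd host. For an even host other than twice the guest it applies with $\theta\le1/2$, and in (E1) with $\theta\le2/H_1^4$.

For the pair $(2c,c)$ in (E2), use Lemma~\ref{lem:double} with $e=c$, with the twin as $d$, and with progressions of $\sqrt\ell$ terms. If $c\nmid d$, at least two thirds of the residue classes modulo $c$ can be paired by $d$. If $d=ic$ with $i>\ell^2$, pair consecutive stretches of $i$ terms in each class.

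In every case the possible proportion of guest edges exceeds $x/(x+x')$ with room to spare. We convert one chunk at a time, and stop just before $(1-\gamma)x$ guest edges are exceeded.

There is one exception. If $s\in\cR$ and we are not in (E4), we make the conversions into $s$ last, and stop just before the total number of $s$-edges exceeds $m_s$. The spare room in its regions makes this point reachable.

Lemma~\ref{lem:double} uses at most $H_2^{O(1)}p/\sqrt\ell$ edges of each shift $d$. This is negligible compared with $\gamma m_d$, by our choice of $(\ell,H)$.

\step{Step 5: the light chunks.}
Suppose that $u>0$. Use coordinates in which $a^*=1$, except in (E3), where we keep $c_0=1$. Ignore the light lengths of multiplicity less than $\ell$ or of size at most $10wh$. Ignore also those within $w$ of a difference $z$ for which more than $p/\ell$ pairs $x,x+z$ share a chunk. In total we ignore at most $k\ell+\ell^{O(1)}p/H$ entries.

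Let $\mu$ be the distribution of the other light entries, so $\|\mu\|_\infty\le1/(\lambda H)$. Let $U$ be the set of $x$ for which $[x,x+w)$ lies in one light chunk and has all its base edges. McDiarmid's inequality gives $\mu(U-x)\le(1+1/h)u$ for all $x$, and $r_c=(1+O(1/h))u^2p$ on the support of $\mu$. So Lemma~\ref{lem:bulk} applies, with $\eta=O(h^{-1/10})$. Outside (E3), fill its rectangles with snakes.

In (E3), select each rectangle with probability $(1-\gamma)\lambda/u$. Split the selected ones according to the residue modulo $a^*$, and fill them with snakes. In the others, pair consecutive rows and turn base edges into $1$-edges by Lemma~\ref{lem:double}. They cover $m_1+\gamma\lambda p/2-O(\eta p)$ vertices, so we can stop just before $m_1$ is exceeded. The shifts use a negligible proportion of each light length.

\step{Step 6: completion.}
All operations since Lemma~\ref{lem:start} have changed the counts by even numbers. Apart from the edges placed by that lemma, each length $c\ne a^*,s$ has been used at most $(1-\gamma/2)m_c$ times. In (E5), read $m_2-m$ for $m_2$ here. So the deficits are nonnegative, and their sum is at most $2\gamma p$.

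We claim that the deficit of $s$ is much smaller than the sum of the others, or at most a tenth of it.
\begin{itemize}
\item If $s\notin\cR$, then $m_s=o(p)$ and its deficit is $o(\gamma p)$. Since \eqref{eq:special} fails, the other deficits sum to at least $\gamma p/300$.
\item In (E4), the deficit of $s$ is at most $\gamma p/4000$, and the same lower bound holds.
\item Otherwise the deficit of $s$ is at most $\ell^{25}$. The conversion into $s$ required another host, a shift, or $\lambda>\varrho^5$. So the other deficits sum to at least $\gamma p/(3H)$.
\end{itemize}
The length of the spare pair also has deficit at least $4$.

Return to coordinates with $a^*=1$. Let $R$ be the set of $x$ such that $x,x+1,x+2$ lie in one reserved chunk and both edges between them are present and unprotected. By the remark at the start of the proof and McDiarmid's inequality,
\[
|R\cap(R-b)\cap(R+c)|\ge\varrho^3p/100>12\gamma p\qquad\text{for all }b,c.
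\]
Set aside one $s$ if its deficit is odd, and the spare pair if the total deficit is then $2$ modulo $4$. Apply Lemma~\ref{lem:finish}, and then insert what was set aside. Every length other than the base now has the right count, and hence so does the base. \qed

\section{Lists with many distinct lengths}\label{sec:dense}

Here we follow the absorption strategy of~\cite{BBKMM,NTV}, but we must absorb vertices as well as lengths. We use three known results.

\begin{theorem}[Pollard~\cite{Po}]\label{thm:pollard}
Let $A,B\subseteq\Z_p$, and let $r(x)$ count the representations of $x$ as $a+b$. For every integer $1\le\tau\le\min\{|A|,|B|\}$, we have $\sum_x\min\{\tau,r(x)\}\ge\tau\min\{p,|A|+|B|-\tau\}$.
\end{theorem}

\begin{lemma}[Montgomery~\cite{Mo}, in the form of {\cite[Proposition~9.3]{BBKMM}}]\label{lem:template}
For $1\le t'\le t$ there is a bipartite graph of maximum degree at most $40$, with parts $X\sqcup Y$ and $Z$, where $|X|=t+t'$, $|Y|=2t$ and $|Z|=3t$, which has a perfect matching after any $t'$ vertices of $X$ are deleted.
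\end{lemma}

\begin{theorem}[Molloy and Reed~\cite{MR}; see~\cite{EGJ}]\label{thm:MR}
For large $\Delta$, the edges of a $3$-uniform hypergraph with degrees at most $\Delta$ and codegrees at most $\Delta^{1/2}$ split into at most $\Delta+\Delta^{5/6}\log^5\Delta$ matchings.
\end{theorem}

\begin{lemma}\label{lem:connect}
Let $\lambda,r\ge\Lambda^{-O(1)}$, and let $S$ be a set of $\lambda p$ lengths. Let $Z$ contain each vertex independently with probability $r$. With high probability the following holds for all $u\ne v$ and every set of at most $\lambda^2r^3p/1000$ forbidden vertices and lengths.

There is a path from $u$ to $v$ with $O(1/\lambda)$ edges and inner vertices in $Z$, whose steps are distinct members of $S$, and which avoids the forbidden lengths and inner vertices. There is also such a path whose steps have the form $c_1,c_1,c_2,c_2,\ldots$, with distinct $c_i\in S$.
\end{lemma}

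\begin{proof}
Let $\alpha=1$ for the first assertion and $\alpha=2$ for the second. Put $A_1=u+\alpha\cdot S$. Let $A_{i+1}$ be the set of $y$ such that $y-\alpha c\in A_i$ for at least $\lambda^2p/8$ elements $c\in S$. Theorem~\ref{thm:pollard} with $\tau=\lambda p/2$ gives
\[
|A_{i+1}|\ge\min\{p,|A_i|+\lambda p/2\}-\lambda p/4.
\]
So $A_t=\Z_p$ for some $t=O(1/\lambda)$.

These sets do not depend on $Z$. With high probability, for all $u$, $i$ and $y\in A_{i+1}\setminus\{u\}$, at least $\lambda^2r^3p/16$ of the choices of $c$ have $y-c,\,y-\alpha c\in Z$. When $i=1$ and $\alpha=2$, we also require the midpoint of $u$ and $y-2c$ to lie in $Z$. Now build the path backwards from $v$. Each forbidden or already used vertex or length excludes at most three choices.
\end{proof}

\begin{proposition}\label{prop:dense}
For every $C$ and large $p$, a list with $k\ge p/\Lambda^C$ is realizable.
\end{proposition}

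\begin{proof}
Put $\lambda=1/(2\Lambda^C)$, and choose
\[
1/\lambda\lll1/\sigma\lll1/\rho\lll1/\rho'\lll1/\eta\lll H.
\]
Fix a set $S$ of $\lambda p$ lengths, each of multiplicity at most $1/\lambda$, and distinguish one copy of each. Fix disjoint $S_1,S_2\subseteq S$ of sizes $\lambda p/4$ and $\rho p/2$. Let $Z,W$ be disjoint random vertex sets of densities $\sigma$ and $\rho$. We may assume that Lemma~\ref{lem:connect} holds for $(S_1,Z)$ and for $(S_2,W)$. We may also assume that $Z$ and $W$ contain about the expected number of edges of each length, and that every vertex has about the expected number of $S_2$-neighbours in $W$.

\step{Step 1: the frequent lengths.}
Suppose that $M$ entries have multiplicity at least $H$, so $M\le(1-\lambda)p$. Scale their multiplicities up to total $p-1$. The new list has at most $p/H$ distinct lengths, so it is realizable by Corollary~\ref{cor:light} and Proposition~\ref{prop:heavy}. If $M=0$, take any Hamilton path.

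Cut this path, which is chosen independently of $Z$ and $W$, into pieces of $1/\eta$ vertices. Retain each piece independently with probability $M/(p(1-\sigma-\rho)^2)\le1-\lambda/2$. Let $R$ be the set of vertices outside $Z\cup W$ in the other pieces, and put $r=|R|/p\ge\lambda/4$. With high probability, the normalized Fourier coefficients of $1_R/r-1$ are at most $p^{-1/3}$.

Delete $Z\cup W$ from the retained pieces. The expected total difference between their length counts and the required multiplicities is $O(\eta p+p/\sqrt{\eta H})=O(\eta p)$. Fix an outcome for which it is $O(\eta p)$, and delete surplus edges. We are left with $O(\sigma p)$ disjoint paths, which use all but $O(\eta p)$ of the $M$ entries.

\step{Step 2: the absorber.}
Given a vertex $v$ and a length $c$, we build a path that can optionally take in both. Choose an edge $\{x,x+c\}$ in $Z$. Join both its ends to $v$ by paths of the second kind in Lemma~\ref{lem:connect}, with lengths from $S_1$. On the resulting cycle, call the first edge of each equal pair \emph{old}, and all other edges \emph{new}. The new edges have the same lengths as the old ones, together with $c$.

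Regard the two new edges at $v$ as one. We obtain an alternating cycle, with vertices $0,1,\ldots,2n-1$, say. Join $i$ to $2n-i$ for $1\le i<n$ by paths of the first kind. These paths together with the old edges form a path from $0$ to $n$. With the new edges instead, they form such a path that also contains $v$ and $c$. The gadget has size $O(\lambda^{-2})$.

Put $t'=\rho'p$ and $t=|W|-t'$. Take two copies of the graph in Lemma~\ref{lem:template} with a common part of size $3t$. In the first, let $X=W$, and let $Y$ consist of vertices of $Z$. In the second, let $X=S_W$ and $Y$ consist of distinguished entries outside $S_1$, with $S_2\subseteq S_W$. Call a vertex and an entry \emph{compatible} if they have a common neighbour.

Build a gadget for each of the $O(\rho p)$ compatible pairs, using new vertices of $Z$ and new lengths of $S_1$. Join the gadgets into one path $P_A$, with all of them in their old state. Suppose that any $t'$ vertices of $W$ and any $t'$ entries of $S_W$ are used elsewhere. Composing the two perfect matchings, we see that $P_A$ can take in all remaining vertices and entries of the template.

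\step{Step 3: an almost spanning forest.}
Call the paths from Step 1 and the unused vertices of $Z$ \emph{special pieces}. Orient them, and let $X^+$ and $X^-$ be their sets of last and first vertices. They number $n=O(\sigma p)$. Regard each vertex of $R$ as a piece too.

Let $\mathcal T$ be the multiset of entries of multiplicity less than $H$ that are in neither $P_A$ nor the template. Counting vertices and entries gives $|\mathcal T|=|R|+n+O(\eta p)$. Let $\nu$ be uniform on a set $S'\subseteq S$ of $\lambda p/2$ lengths whose distinguished copies lie in $\mathcal T$. Define a probability measure $\mu$ by requiring $(|R|-n)\mu+2n\nu$ to be proportional to the multiplicities in $\mathcal T$.

Then $\mu\ge1_{S'}/(2p)$. For $\xi\ne0$, at least half of the points $\xi c/p$ with $c\in S'$ are at distance $\Omega(\lambda)$ from any given phase. So $1-|\sum_c\mu(c)e_p(\xi c)|=\Omega(\lambda^3)$.

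Give weight $\nu(c)/r$ to each step $c$ from $X^+$ into $R$, and to each step $c$ from $R$ into $X^-$. The weights entering and leaving $x\in R$ in this way are
\[
\psi^+(x)=\frac1r\sum_c\nu(c)1_{X^+}(x-c),\qquad\psi^-(x)=\frac1r\sum_c\nu(c)1_{X^-}(x+c).
\]
Both functions have mean $n/|R|$ on $\Z_p$. By Cauchy--Schwarz, their normalized Fourier transforms have $\ell^1$-norm $O(\sqrt\sigma\lambda^{-3/2})$. Solving frequency by frequency, we find real functions $\phi^\pm$ of mean zero with
\[
\phi^-(x)+\sum_c\mu(c)\phi^+(x+c)=\frac n{|R|}-\psi^-(x),\qquad
\phi^+(x)+\sum_c\mu(c)\phi^-(x-c)=\frac n{|R|}-\psi^+(x).
\]
Their Fourier $\ell^1$-norms are $O(\sqrt\sigma\lambda^{-9/2})=o(1)$. Give each step from $x\in R$ to $x+c\in R$ the positive weight
\[
\frac{\mu(c)}r\Bigl(1-\frac n{|R|}+\phi^-(x)+\phi^+(x+c)\Bigr).
\]
Share the weight of each step equally among the copies of its length in $\mathcal T$.

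If $1_R/r$ were replaced by $1$ in these sums, every piece would have weight exactly $1$ leaving it and entering it, and every entry would have weight $1+O(\eta/\lambda)$. Each actual error is a convolution of a function bounded by $\Lambda^{O(1)}$ with $1_R/r-1$, or with its product by $\phi^\pm$, normalized by $1/p$. By Parseval's identity, it has mean square at most $\Lambda^{O(1)}p^{-2/3}$. So all but $p^{0.9}$ of the ends and entries have weight $1+O(\eta/\lambda)$. All have weight at most $\Lambda^{O(1)}$, and we discard the exceptions.

Assign the pieces randomly to $1/\eta$ layers, and put $\Delta=\sqrt p$. Consider the triples formed by the last vertex of a piece, the first vertex of a piece in the next layer, and an entry equal to the step between them. Keep each triple with probability $\Delta/\eta$ times its weight. The resulting hypergraph has degrees at most $(1+O(\eta/\lambda))\Delta$, codegrees at most $H$, and $(1-O(\eta/\lambda))\Delta(|R|+n)$ edges. By Theorem~\ref{thm:MR}, some matching joins the pieces into $n'=O(\eta p/\lambda)$ paths. The layers prevent cycles.

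\step{Step 4: completion.}
Exactly $n'$ entries outside $P_A$ and the template are unused. Place them on disjoint edges inside $W$. Join these edges, the $n'$ paths and $P_A$ into one path, by Lemma~\ref{lem:connect} for $(S_2,W)$.

There are $2n'$ connecting paths, each with one more edge than inner vertices. So we have used equally many vertices of $W$ and entries of $S_W$, and this number is $O(n'/\rho)\le t'$. Extend the path into $W$, one edge with length in $S_2$ at a time, until both numbers equal $t'$. Then $P_A$ takes in everything that remains.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $C_1$ be given by Corollary~\ref{cor:light}, and let $C_2\ge C_1$ be given by Proposition~\ref{prop:heavy}. Let $p$ be large, and consider a list of $p-1$ lengths.

If $k>p/\Lambda^{C_2}$, the list is realizable by Proposition~\ref{prop:dense}. Suppose that $k\le p/\Lambda^{C_2}$. If some multiplicity is at least $p/\Lambda^{C_1}$, Proposition~\ref{prop:heavy} applies. Otherwise Corollary~\ref{cor:light} applies. \qed

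\end{document}
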